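# A Superpolynomial Separation of RLDCs from LDCs and from RLCCs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct 2-query relaxed locally decodable codes (RLDCs) with constant alphabet size and length $\exp(\exp(O((\log\log k)^2)))$. Locally decodable codes (LDCs) with the same parameters need length $2^{\Omega(k)}$, so this gives a superpolynomial separation between the two notions. The previous gap, due to [Gur, Minzer, Weissenberg, Zheng, 2025], was $\tilde O(k^2)$ versus $\tilde\Omega(k^3)$. Our codes also show that the exponential lower bound of [Block et al., CCC 2023] for binary 2-query RLDCs fails over larger constant alphabets, which answers a question of theirs.

The separation comes from an equivalence. Up to a polynomial change in length, 2-query RLDCs with soundness error below $1/2$ are the same as LDCs with any constant number of queries. The threshold is sharp, since error $1/2+\varepsilon$ is achievable at length $\tilde O(k^2)$.

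We then prove that 2-query relaxed locally *correctable* codes (RLCCs) need exponential length over every constant alphabet, which separates RLDCs from RLCCs as well. Finally, we show that the optimal soundness error of 2-query PCPs of proximity is $1/2$, settling a problem of Gur et al.

## 1 Introduction

A locally decodable code [KT] allows one to recover any chosen bit of a message by reading a few symbols of a noisy encoding of it. Throughout, distances are relative Hamming distances, and decoders are randomized and may be adaptive.

**Definition 1.1.** A code $C\colon\{0,1\}^k\to\Sigma^n$ is a *$(q,\delta,s)$-LDC* if there is a $q$-query algorithm $\mathsf{Dec}$ such that $\Pr[\mathsf{Dec}(y,i)\ne x_i]\le s$ for every message $x$, every $i\in[k]$ and every $y$ that is $\delta$-close to $C(x)$.

For constant $q\ge3$, all known constructions have superpolynomial length [Yek, Efr, BPP], while the known lower bounds are polynomial [KT, KdW, AGKM]. The case $q=2$ is understood.

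**Theorem 1.2 ([KdW]).** *Fix $\Sigma$, $\delta>0$ and $s<1/2$. Every $(2,\delta,s)$-LDC $C\colon\{0,1\}^k\to\Sigma^n$ has $n\ge2^{\Omega(k)}$.*

This covers adaptive decoders too, since one can guess the first answer [KT].

### 1.1 Relaxed Decoding, Relaxed Correction and PCPs of Proximity

#### 1.1.1 Relaxed Locally Decodable Codes

Ben-Sasson, Goldreich, Harsha, Sudan and Vadhan [BGHSV] proposed letting the decoder abort on corrupted words.

**Definition 1.3.** A code $C\colon\{0,1\}^k\to\Sigma^n$ is a *$(q,\delta,c,s)$-RLDC* if there is a $q$-query algorithm $\mathsf{Dec}$ with outputs in $\{0,1,\bot\}$ such that, for all $x$ and $i$:

- **Completeness:** $\Pr[\mathsf{Dec}(C(x),i)=x_i]\ge c$.
- **Soundness:** if $y$ is $\delta$-close to $C(x)$, then $\Pr[\mathsf{Dec}(y,i)=1-x_i]\le s$.

The standard setting is $c=1$ and $s=1/3$. The definition in [GMWZ] includes a third condition, which our main construction also meets:

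- **Success rate:** if $y$ is $\delta$-close to $C(x)$, then $\Pr[\mathsf{Dec}(y,i)=x_i]\ge2/3$ for at least a $1-16\delta$ fraction of the indices $i$.

**Comparing RLDCs with LDCs.** For large constant $q$, the optimal length of an RLDC is $k^{1+\Theta(1/q)}$ [BGHSV, GGS]. The known lower bounds for LDCs have the same form, and [BGHSV] asked whether the relaxation provably shortens codes. Gur, Minzer, Weissenberg and Zheng [GMWZ] showed that it does. They built 3-query RLDCs of length $\tilde O(k^2)$ over a constant alphabet, whereas 3-query LDCs need length $\tilde\Omega(k^3)$ [AGKM]. For any $q\ge3$, a superpolynomial gap would require a superpolynomial lower bound for LDCs, which is a major open problem.

**The case of two queries.** Here the required lower bound is available, but earlier results suggested that relaxation does not help. Gur and Lachish [GL] conjectured that 2-query RLDCs have exponential length. Block et al. [BBC+] proved this for binary codes with perfect completeness, and left larger alphabets open. Cheng, Li and Mao [CLM], extending work on linear codes [GKMM], showed that a non-adaptive 2-query RLDC with $c=1$ and $s<|\Sigma|^{-2}$ is a 2-query LDC.

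#### 1.1.2 Relaxed Locally Correctable Codes

Gur, Ramnarayan and Rothblum [GRR] introduced the analogous notion for recovering symbols of the codeword.

**Definition 1.4.** A set $\mathcal C\subseteq\Sigma^n$ is a *$(q,\delta,c,s)$-RLCC* if there is a $q$-query algorithm $\mathsf{Cor}$ such that, for all $z\in\mathcal C$ and $v\in[n]$:

- **Completeness:** $\Pr[\mathsf{Cor}(z,v)=z_v]\ge c$.
- **Soundness:** if $y$ is $\delta$-close to $z$, then $\Pr[\mathsf{Cor}(y,v)\notin\{z_v,\bot\}]\le s$.

Asadi and Shinkar [AS], improving on [CGS], constructed RLCCs of length $k^{1+O(1/q)}$, matching the form of the bound for RLDCs. We know of no earlier separation between the optimal lengths of RLDCs and RLCCs.

#### 1.1.3 PCPs of Proximity

**Definition 1.5.** A *$q$-query PCP of proximity* (PCPP) for $\mathcal L\subseteq\Sigma_0^n$, with proximity parameter $\eta$ and soundness error $s$, is a verifier that makes $q$ queries in total to an input $w\in\Sigma_0^n$ and to a proof over an alphabet $\Sigma\supseteq\Sigma_0$. It satisfies:

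- **Completeness:** if $w\in\mathcal L$, then some proof is accepted with probability $1$.
- **Soundness:** if $w$ is $\eta$-far from $\mathcal L$, then every proof is accepted with probability at most $s$.

The codes of [GMWZ] are built from a 3-query PCPP with arbitrarily small constant soundness error. That paper asks whether two queries suffice for such a PCPP.

### 1.2 Main Results

#### 1.2.1 2-Query RLDCs are Superpolynomially Shorter than 2-Query LDCs

**Theorem 1.6.** *For every $\varepsilon>0$ there are $\delta>0$ and an alphabet $\Sigma$ such that, for all large $k$, there is a $(2,\delta,1,\varepsilon)$-RLDC $C\colon\{0,1\}^k\to\Sigma^n$ that meets the success-rate condition and has*
$$n\le\exp\big(\exp(O((\log\log k)^2))\big).$$
*With length $\exp(\exp(O(\sqrt{\log k\log\log k})))$, the decoder can be made non-adaptive.*

Both lengths are $2^{k^{o(1)}}$. By Theorem 1.2, an LDC with the same number of queries, alphabet and radius has length $2^{\Omega(k)}$.

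#### 1.2.2 2-Query RLDCs are Equivalent to Constant-Query LDCs

Theorem 1.6 follows from a characterization of what the relaxation gains at two queries.

**Theorem 1.7.**

1. *Fix $q_0,\Sigma_0$ and $\delta_0,\varepsilon>0$. There are $\Sigma$ and $\delta>0$ such that every $(q_0,\delta_0,1/3)$-LDC $\{0,1\}^k\to\Sigma_0^n$ yields a $(2,\delta,1,\varepsilon)$-RLDC $\{0,1\}^k\to\Sigma^{n'}$ with $n'\le k\cdot\mathrm{poly}(n)$. This RLDC meets the success-rate condition.*
2. *If $\Delta:=c-2s>0$, then every $(2,\delta,c,s)$-RLDC over $\Sigma$ is itself an $\big(O(|\Sigma|^7/\Delta^4),\ \frac{\Delta\delta}{6(|\Sigma|+1)},\ \frac13\big)$-LDC.*

In particular, any superpolynomial improvement of Theorem 1.6 would improve the best known constant-query LDCs. We also obtain an unconditional separation between polynomial and superpolynomial length. In the next statement, codes have constant alphabet size, constant radius and error $1/3$, and RLDCs have perfect completeness.

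**Corollary 1.8.** *For some $q\in\{2,3\}$, there is a family of $q$-query RLDCs of polynomial length, but there is no family of $q$-query LDCs of polynomial length.*

The condition $s<c/2$ marks a real change in behavior. Just above it, polynomial length is achievable unconditionally.

**Theorem 1.9.** *For every $\varepsilon>0$ there are $\delta>0$ and $\Sigma$ such that, for all large $k$, there is a $(2,\delta,1,\frac12+\varepsilon)$-RLDC over $\Sigma$ of length $\tilde O(k^2)$.*

#### 1.2.3 2-Query RLCCs Have Exponential Length

For correction, the relaxation gives no such gain.

**Theorem 1.10.** *Fix $\Sigma$, $\delta>0$ and $c,s$ with $c-s>1/2$. Every $(2,\delta,c,s)$-RLCC $\mathcal C\subseteq\Sigma^n$ satisfies $\log|\mathcal C|=O(\log n)$.*

The theorem covers the standard setting, non-linear codes and adaptive correctors, and the Hadamard code shows that it is tight. For non-relaxed zero-error correctors over large alphabets, such a bound was proved in [BGT]. Together, Theorems 1.6 and 1.10 separate RLDCs from RLCCs, with lengths $2^{k^{o(1)}}$ and $2^{\Omega(k)}$ respectively.

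**Other implications.** The same arguments determine the best soundness error of 2-query PCPPs.

**Theorem 1.11.**

1. *For every $\varepsilon>0$ there is $\eta<1$ such that the following holds for every fixed $\Sigma_0$. The set of inputs accepted by a size-$N$ circuit over $\Sigma_0$ has a 2-query PCPP with proximity parameter $\eta$, soundness error $\frac12+\varepsilon$, constant alphabet size and proof length $\tilde O(N)$.*
2. *For every $\eta<1$ there is a family of languages $\mathcal L\subseteq\Sigma_0^n$, over a fixed alphabet and with polynomial-size circuits, such that the following holds for every fixed $s<1/2$. Any 2-query PCPP for $\mathcal L$ with proximity parameter $\eta$ and soundness error $s$ has alphabet size $n^{\Omega(1)}$, whatever its proof length.*

### 1.3 Techniques in our Construction

Our starting point is the layout used in [BGHSV, GMWZ]. Half of the codeword is a *shared part*, which the adversary can corrupt only slightly. The rest consists of one *block* per message bit. A block is a tiny fraction of the codeword, so the adversary may rewrite it entirely.

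In [GMWZ] the block is a PCPP. Two queries check it, and a third compares it with the shared part. We observe that if the shared part is an LDC, then the block needs no internal check. A single symbol can hold the LDC decoder's entire view, and a false view must disagree with the shared part.

**A first example.** This idea already gives a superpolynomial separation. Let $m=O(\sqrt k)$ satisfy $\binom m2\ge k$. Assign to each $i\in[k]$ a distinct pair $\{j_i,l_i\}\subseteq[m]$, with indicator vector $a_i\in\mathbb F_8^m$. Put $f_x(z)=\sum_ix_iz_{j_i}z_{l_i}$, so that $f_x(a_i)=x_i$.

The shared part is $k$ copies of the table of $f_x\colon\mathbb F_8^m\to\mathbb F_8$. For each $d\in\mathbb F_8^m$, block $i$ stores the polynomial $\lambda\mapsto f_x(a_i+\lambda d)$. It has degree at most 2 and constant term in $\{0,1\}$, so it fits in 7 bits. The decoder reads the polynomial $P$ stored for a random $d$, and picks a random $\lambda\ne0$. It outputs $P(0)$ if $P(\lambda)$ matches the entry $a_i+\lambda d$ of a random copy of the table, and $\bot$ otherwise.

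If $P(0)\ne x_i$, then $P$ agrees with the true polynomial on at most 2 of the 7 choices of $\lambda$. The table entry is uniformly distributed, so it is corrupted with probability at most $2\delta$. For $\delta=1/42$ the error is at most $2/7+1/21=1/3$. This is a 2-query RLDC of length $2k\cdot8^m=2^{O(\sqrt k)}$.

The check is the classical line-versus-point test, which also underlies the locally decode/reject codes of [MR].

**General LDCs.** In general, a false view may differ from the true one in a single position. We amplify this difference by repeating the clause-versus-variable test of [FRS] in parallel.

A second difficulty is that an LDC decoder may err on valid codewords, as the decoder of the shortest known LDC does [BPP]. Some honest views then point to the wrong bit, and a perfectly complete decoder must accept them. We give each block a small supply of *tickets*. An exceptional view must name a ticket, and that ticket must name it back. A bounded-degree concentrator lets the honest encoder assign tickets using names of constant size, while a cheater runs out of tickets. The closest earlier work we know is [BV], which removes completeness error from PCPs using threshold circuits, at the cost of additional queries.

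### 1.4 Techniques in our Lower Bounds

As in [KT, GL], we call a position *heavy* if it is queried often, and *light* otherwise. The adversary can rewrite all heavy positions, and we compare two ways of doing so.

The first attack, which also appears in [BBC+, GKMM], copies the heavy symbols of another codeword. It shows that runs reading two heavy positions contribute at most $s$ to completeness. Every other run reads at most one heavy position. The second attack therefore optimizes each heavy symbol separately. Its value is at least $c-s$ for the correct answer and at most $s$ for the wrong one. This value can be estimated from a constant number of light queries, which gives an LDC when $c>2s$.

For RLCCs we first pass to a subcode of density $n^{-O(1)}$ on which every bounded quadratic statistic of the light positions is nearly constant. The potential function is von Neumann entropy, as in the bound of [Nay] that underlies [KdW]. On this subcode, the two attacks show that correcting a symbol with $r$ likely values requires reading a symbol with at least $r+1$ likely values. Since the alphabet is finite, every symbol has just one likely value, and the subcode is a single word.

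### 1.5 Discussion and Open Problems

We do not obtain 2-query RLDCs of polynomial length in the standard setting. By Theorem 1.7, their existence is equivalent to the long-standing question of whether constant-query LDCs of polynomial length exist. For the same reason, we cannot say which value of $q$ works in Corollary 1.8.

Like those of [GMWZ], our codes are not binary, and separating the lengths of binary RLDCs and LDCs remains open. Our converse also leaves out the boundary $s=c/2$, which includes the setting $c=2/3$, $s=1/3$.

## 2 Preliminaries

**Notations.** We write $[n]=\{1,\dots,n\}$, and $A=|\Sigma|$ when the alphabet is clear. In our constructions, different positions hold symbols of different formats, and $\Sigma$ is the union of these formats. The decoder reads a symbol of the wrong format as a fixed symbol of the right one. This does not increase the distance to any codeword.

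### 2.1 Locally Decodable Codes

We use two known constructions.

**Theorem 2.1 ([BPP, Theorem 3]).** *There are binary codes of length $\exp(\exp(O((\log\log k)^2)))$ with a 3-query decoder that succeeds with probability at least $3/4-3\delta-o(1)$ when a $\delta$ fraction of the positions is corrupted.*

**Theorem 2.2 ([Efr]).** *There are codes of length $n=\exp(\exp(O(\sqrt{\log k\log\log k})))$ over a fixed alphabet with a non-adaptive 3-query decoder that never errs on codewords. The decoder's randomness is a uniform element of $[n]$, and each query is uniform in $[n]$.*

### 2.2 Concentrators

The following graphs go back to Pinsker [Pin]. We include the standard derivation from expanders.

**Lemma 2.3.** *For every integer $g\ge2$ there is $d$ such that the following holds for every multiple $m\ge d$ of $g$. There is a bipartite multigraph with $m$ left vertices of degree $d$ and $m/g$ right vertices of degree $gd$, in which every set of at most $m/(2g)$ left vertices can be matched to distinct neighbors.*

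*Proof.* Take a $d$-regular bipartite expander with $m$ vertices on each side, whose normalized biadjacency matrix $W$ has second singular value $\lambda$ with $\lambda^2\le1/(2g)$. For a left set $S$ of size at most $m/(2g)$, with neighborhood $\Gamma(S)$,
$$|S|^2=\langle W1_S,1_{\Gamma(S)}\rangle^2\le\Big(\frac{|S|^2}m+\lambda^2|S|\Big)|\Gamma(S)|\le\frac{|S|\,|\Gamma(S)|}g.$$
Thus $|\Gamma(S)|\ge g|S|$. Merge the right vertices in groups of $g$ and apply Hall's theorem. ∎

### 2.3 The Structure of a 2-Query Algorithm

A 2-query algorithm is a distribution over decision trees $\tau$ of depth 2. Let $V(\tau)$ be the set of positions that appear in $\tau$, and let $p(u)=\Pr[u\in V(\tau)]$. Since $|V(\tau)|\le A+1$, we have $\sum_up(u)\le A+1$.

Fix a set $H$ of positions. Call them heavy, and call the others light. For an output $j$ and a word $y$, define:

- $G^j(y)$, the probability that the run on $y$ reads no heavy position and outputs $j$.
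- $T^j_{a,\sigma}(y)$, for $a\in H$ and $\sigma\in\Sigma$, the probability that after $y_a$ is replaced by $\sigma$, the run reads $a$, reads no other heavy position, and outputs $j$.
- $B^j(y)$, the probability that the run on $y$ reads two distinct heavy positions and outputs $j$.

The first two quantities depend only on the light symbols of $y$, and the third depends only on its heavy symbols. We have $\sum_jT^j_{a,\sigma}(y)\le p(a)$, and
$$\Pr[\text{output }j\text{ on }y]=G^j(y)+\sum_{a\in H}T^j_{a,y_a}(y)+B^j(y).\tag{1}$$
Define
$$\mathrm{val}^j(y)=G^j(y)+\sum_{a\in H}\max_\sigma T^j_{a,\sigma}(y),$$
which depends only on the light symbols.

**Fact 2.4.** *For all $y$ and $j$:*

1. *Some word that agrees with $y$ outside $H$ yields output $j$ with probability at least $\mathrm{val}^j(y)$.*
2. *$\mathrm{val}^j(y)\ge\Pr[\text{output }j\text{ on }y]-B^j(y)$.*

*Proof.* Both items follow from (1). For the first, place a maximizing symbol at each $a\in H$. ∎

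## 3 From LDCs to 2-Query RLDCs

In this section we prove the first item of Theorem 1.7 and deduce Theorem 1.6.

### 3.1 Decoding Lists

Let $C\colon\{0,1\}^k\to\Sigma_0^n$. A *rule* $\omega$ consists of positions $u_1(\omega),\dots,u_q(\omega)\in[n]$ and a function $\varphi_\omega\colon\Sigma_0^q\to\{0,1\}$. Its *true view* on $x$ is the restriction of $C(x)$ to these positions.

**Definition 3.1.** A *$(q,K,\theta)$-decoding list* of size $N$ assigns to each $i\in[k]$ a multiset $\Omega_i$ of $N$ rules such that:

- **Correctness:** for every $x$, all but at most a $\theta$ fraction of the rules in $\Omega_i$ map their true view to $x_i$.
- **Smoothness:** for uniform $\omega\in\Omega_i$ and $h\in[q]$, we have $\Pr[u_h(\omega)=u]\le K/n$ for every $u$.

The next lemma is the smoothing argument of [KT], followed by rounding.

**Lemma 3.2.** *A $(q_0,\delta_0,1/3)$-LDC over $\Sigma_0$ has a $(q,3/\delta_0,0.34)$-decoding list of size $N$, where $q=|\Sigma_0|^{q_0}$ and $n\le N\le O_{q_0,|\Sigma_0|}(n^q)$.*

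*Proof.* Fix $i$. By reading every position in its decision tree, and padding, we may view the decoder as a distribution over rules with $q$ positions.

Let $H$ be the set of positions whose expected number of occurrences in a rule exceeds $q/(\delta_0n)$. Then $|H|\le\delta_0n$. In each rule, answer the queries to $H$ with a fixed symbol, and replace those queries by uniformly random ones whose answers are ignored. On $C(x)$, this simulates the decoder on a word that is $\delta_0$-close to $C(x)$. The resulting distribution $\mu$ over rules therefore has error at most $1/3$, and it is smooth with $K=1/\delta_0+1\le2/\delta_0$.

There are $M=n^q2^{|\Sigma_0|^q}$ possible rules. Take $\lfloor100M\mu(\omega)\rfloor$ copies of each rule $\omega$. This gives at least $99M$ copies, and we keep $N=99M$ of them. The probability of each rule grows by a factor of at most $100/99$, which gives both conditions. ∎

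**Lemma 3.3.** *Fix $q,K,\Sigma_0$ and $\varepsilon>0$. There are $t$, $\Sigma$ and $\delta>0$ such that the following holds. If $C$ has a $(q,K,0.34)$-decoding list of size $N\ge n$, then there is a $(2,\delta,1,\varepsilon)$-RLDC over $\Sigma$, of length $O(kN^t)$, that meets the success-rate condition. If the list has $\theta=0$, the decoder can be taken non-adaptive.*

### 3.2 The Construction

We may assume $\varepsilon\le1/6$. Let $g=\lceil4/\varepsilon\rceil$ and take $d$ from Lemma 2.3. Choose $t$ and then $\delta$ so that
$$\gamma:=e^{-2(0.06)^2t}\le\frac1{2g},\qquad\Big(1-\frac1q\Big)^{0.2t}\le\frac\varepsilon4,\qquad\delta=\frac{\varepsilon}{8K^t}.$$
By repeating each rule $gd$ times, we may assume that $N$ is a multiple of $gd$.

A *bundle* for $i$ is a tuple $b=(\omega_1,\dots,\omega_t)\in\Omega_i^t$. A tuple of views $z=(z_1,\dots,z_t)\in(\Sigma_0^q)^t$ *supports* a bit $\beta$ at $b$ if $\varphi_{\omega_l}(z_l)=\beta$ for at least $0.6t$ indices $l$. The bundle is *typical* for $x$ if its true views support $x_i$. By Hoeffding's inequality, at most a $\gamma$ fraction of the bundles are atypical.

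For each $i$, identify the $N^t$ bundles with the left side of the graph from Lemma 2.3, and call its right vertices *tickets*. Since $\gamma\le1/(2g)$, for each $x$ we can fix a matching of the atypical bundles to adjacent tickets.

**The code.** Block $i$ of the encoding of $x$ has two kinds of positions.

- Each bundle $b$ holds a triple $(\beta,z,\pi)$. Here $\beta=x_i$, and $z$ is the tuple of true views. If $b$ is atypical, then $\pi\in[d]$ specifies the edge to its matched ticket. Otherwise $\pi=1$.
- Each ticket holds an element of $[gd]$, which specifies an incident edge and so names one bundle. A matched ticket names its partner, and an unmatched ticket holds $1$.

The blocks have total length $P=k(1+1/g)N^t\ge n^t$. The shared part consists of $\lceil P/n^t\rceil$ copies of the table
$$(u_1,\dots,u_t)\in[n]^t\ \longmapsto\ \big(C(x)_{u_1},\dots,C(x)_{u_t}\big).$$
The shared part is at least half of the codeword. The total length is at most $3P$, and the alphabet has constant size.

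**The decoder.** On index $i$, choose a bundle $b=(\omega_1,\dots,\omega_t)$, a vector $h\in[q]^t$ and a copy of the table, uniformly and independently. Let $U$ be the position $(u_{h_1}(\omega_1),\dots,u_{h_t}(\omega_t))$ in that copy.

1. Read $(\beta,z,\pi)$ at $b$.
2. If $z$ supports $\beta$, read position $U$. Output $\beta$ if it holds $(z_{1,h_1},\dots,z_{t,h_t})$, and $\bot$ otherwise.
3. If $z$ does not support $\beta$, read the ticket specified by $\pi$. Output $\beta$ if it names $b$, and $\bot$ otherwise.

### 3.3 Proof of Lemma 3.3

**Completeness.** On a codeword, typical bundles pass Step 2 and atypical bundles pass Step 3. In both cases the output is $x_i$.

**Soundness.** Let $y$ be $\delta$-close to the encoding of $x$. If the decoder outputs $1-x_i$, then one of the following events occurs.

- *Step 3 is reached and passed.* Each ticket of $y$ names one bundle, so at most $N^t/g$ bundles pass Step 3. This event has probability at most $1/g\le\varepsilon/4$.
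- *The bundle $b$ is atypical.* This has probability at most $\gamma\le\varepsilon/8$.
- *Position $U$ is corrupted.* At most a $2\delta$ fraction of the shared part is corrupted. The $t$ coordinates of $U$ are independent, so by smoothness $U$ has density at most $K^t$ with respect to the uniform distribution on the shared part. This event has probability at most $2K^t\delta=\varepsilon/4$.
- *The bundle is typical, $U$ is not corrupted, and Step 2 outputs $1-x_i$.* Fix a typical $b$ whose claimed views support $1-x_i$. Its true views support $x_i$, so at least $0.2t$ of the claimed views differ from the true ones. For each such view, $h_l$ selects a differing entry with probability at least $1/q$, independently. This event therefore has probability at most $(1-1/q)^{0.2t}\le\varepsilon/4$.

The total is at most $\varepsilon$.

**Success rate.** At most $3\delta P$ positions of $y$ are corrupted. So the fraction of indices $i$ for which more than a quarter of the bundles are corrupted is at most $12(1+1/g)\delta\le16\delta$. For any other $i$, the decoder outputs $x_i$ unless $b$ is corrupted, $b$ is atypical, or $U$ is corrupted. These events have total probability at most $1/4+\varepsilon/8+\varepsilon/4<1/3$.

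**Non-adaptivity.** If $\theta=0$, all bundles are typical. We may then replace Step 3 by "output $\bot$", and the decoder always reads $b$ and $U$. ∎

*Proof of Theorem 1.7(1).* Combine Lemmas 3.2 and 3.3. ∎

*Proof of Theorem 1.6.* For large $k$, the code of Theorem 2.1 is a $(3,0.02,1/3)$-LDC, so Theorem 1.7(1) gives the first claim. The code of Theorem 2.2 has a $(3,1,0)$-decoding list of size $n$, so Lemma 3.3 gives the second. ∎

## 4 From 2-Query RLDCs to LDCs

In this section we prove the second item of Theorem 1.7, using the notation of Section 2.3.

**Lemma 4.1.** *For every 2-query algorithm, set $H$, output $j$ and $\gamma\in(0,1)$, one can estimate $\mathrm{val}^j(y)$ to within $\pm\gamma$, with probability at least $2/3$, using $O(A^7/\gamma^4)$ non-adaptive queries to light positions.*

*Proof.* For $a\in H$ with $p(a)>0$, put $t_{a,\sigma}=T^j_{a,\sigma}(y)/p(a)$. This is the probability of the event defining $T^j_{a,\sigma}(y)$, conditioned on $a\in V(\tau)$. Sample $m=\lceil A(A+1)^2/\gamma^2\rceil$ trees from this conditional distribution and read all their light positions. This gives empirical estimates $\hat t_{a,\sigma}$ for all $\sigma$, and
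$$\mathbb E\Big|\max_\sigma\hat t_{a,\sigma}-\max_\sigma t_{a,\sigma}\Big|\le\Big(\sum_\sigma\mathrm{Var}\,\hat t_{a,\sigma}\Big)^{1/2}\le\sqrt{\frac A{4m}}\le\frac\gamma{2(A+1)}.$$

Now sample a tree $\tau$ and read its light positions. Using fresh samples for each $a$, compute
$$Z=\mathbf 1[\text{the run of }\tau\text{ reads no heavy position and outputs }j]+\sum_{a\in V(\tau)\cap H}\max_\sigma\hat t_{a,\sigma}.$$
Position $a$ appears in this sum with probability $p(a)$, and $\sum_ap(a)\le A+1$. Hence $|\mathbb EZ-\mathrm{val}^j(y)|\le\gamma/2$.

Since $0\le Z\le A+2$, Chebyshev's inequality shows that the average of $\lceil3(A+2)^2/\gamma^2\rceil$ independent copies of $Z$ is within $\gamma/2$ of $\mathbb EZ$ with probability at least $2/3$. Each copy uses $O(A^2m)$ queries, all chosen in advance. ∎

*Proof of Theorem 1.7(2).* Fix $i$, consider the relaxed decoder for $i$, and set
$$H=\Big\{u:p(u)>\frac{2(A+1)}{\delta n}\Big\},\qquad\delta'=\frac{\Delta\delta}{6(A+1)}.$$
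Then $|H|\le\delta n/2$ and $\delta'\le\delta/2$. Let $y$ be $\delta'$-close to $C(x)$.

**The wrong bit has small value.** Any word that agrees with $y$ outside $H$ is $\delta$-close to $C(x)$. By Fact 2.4(1) and soundness, $\mathrm{val}^{1-x_i}(y)\le s$.

**The correct bit has large value.** Take any $x'$ with $x'_i\ne x_i$. The word that equals $C(x)$ on $H$ and $C(x')$ elsewhere is $\delta$-close to $C(x')$. On it, the decoder outputs $x_i$ with probability at least $B^{x_i}(C(x))$. Soundness gives $B^{x_i}(C(x))\le s$.

Let $\tilde y$ equal $C(x)$ on $H$ and $y$ elsewhere. A tree $\tau$ runs identically on $\tilde y$ and on $C(x)$, unless $V(\tau)$ contains a corrupted light position. This has probability at most $\delta'n\cdot\frac{2(A+1)}{\delta n}=\Delta/3$. By Fact 2.4(2),
$$\mathrm{val}^{x_i}(y)=\mathrm{val}^{x_i}(\tilde y)\ge c-\frac\Delta3-s=s+\frac{2\Delta}3.$$

**The decoder.** Estimate $\mathrm{val}^1(y)$ to within $\pm\Delta/4$ using Lemma 4.1, and output $1$ exactly when the estimate exceeds $s+\Delta/3$. By the two bounds above, the output is $x_i$ with probability at least $2/3$. ∎

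## 5 An Exponential Lower Bound for 2-Query RLCCs

In this section we prove Theorem 1.10.

### 5.1 A Regularity Lemma for Quadratic Statistics

For $y\in\Sigma^n$, let $\psi_y=n^{-1/2}\sum_ue_{(u,y_u)}$, a unit vector in $\mathbb R^{[n]\times\Sigma}$. A function $Q\colon\Sigma^n\to\mathbb R$ is a *$\Lambda$-bounded statistic* if, up to an additive constant, $Q(y)=\psi_y^{\mathsf T}M\psi_y$ for a symmetric matrix $M$ of operator norm at most $\Lambda$.

**Lemma 5.1.** *For every nonempty $\mathcal C\subseteq\Sigma^n$ and $\eta\in(0,1)$ there is a nonempty $\mathcal D\subseteq\mathcal C$ with*
$$\ln\frac{|\mathcal C|}{|\mathcal D|}\le\frac{2\ln(4/\eta)}{\eta^2}\ln(nA)$$
*such that, for uniform $z\in\mathcal D$, every $\Lambda$-bounded statistic satisfies $\mathbb E|Q(z)-\mathbb EQ|\le\Lambda\eta$.*

*Proof.* For a set $\mathcal D$, let $\rho_{\mathcal D}=\mathbb E_{z\in\mathcal D}\,\psi_z\psi_z^{\mathsf T}$. Its von Neumann entropy $S(\rho)=-\mathrm{tr}(\rho\ln\rho)$ lies in $[0,\ln(nA)]$. We use the quantum Pinsker inequality $D(\rho\|\rho')\ge\frac12\|\rho-\rho'\|_1^2$, where $D$ is relative entropy and $\|\cdot\|_1$ is the trace norm (see [Wat, Chapter 5]). For $\rho=\alpha\rho_++(1-\alpha)\rho_-$ it gives
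$$S(\rho)-\alpha S(\rho_+)-(1-\alpha)S(\rho_-)=\alpha D(\rho_+\|\rho)+(1-\alpha)D(\rho_-\|\rho)\ge\frac{\alpha(1-\alpha)}2\|\rho_+-\rho_-\|_1^2.\tag{2}$$

Start with $\mathcal D=\mathcal C$, and suppose the conclusion fails. After scaling, there is $Q(z)=\psi_z^{\mathsf T}M\psi_z$ with $\|M\|\le1$ and $\mathbb E|Q-\mathbb EQ|>\eta$. Split $\mathcal D$ into $\mathcal D_+=\{z:Q(z)>\mathbb EQ\}$ and its complement $\mathcal D_-$. Let $\alpha=|\mathcal D_+|/|\mathcal D|$, and let $\rho_\pm$ be the matrices of the two parts.

The positive and negative parts of $Q-\mathbb EQ$ both have mean greater than $\eta/2$, and both are at most 2. Hence $\alpha$ and $1-\alpha$ exceed $\eta/4$, and
$$\|\rho_+-\rho_-\|_1\ge\mathrm{tr}\big(M(\rho_+-\rho_-)\big)\ge\frac\eta{2\alpha}+\frac\eta{2(1-\alpha)}=\frac{\eta}{2\alpha(1-\alpha)}.$$
The right side of (2) is thus at least $\eta^2/(8\alpha(1-\alpha))\ge\eta^2/2$. So one of the two parts has entropy at most $S(\rho_{\mathcal D})-\eta^2/2$. Replace $\mathcal D$ by that part and repeat.

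The process stops after at most $2\ln(nA)/\eta^2$ steps, and each step keeps at least an $\eta/4$ fraction of the set. ∎

### 5.2 Proof of Theorem 1.10

Let $\mathcal C$ be a $(2,\delta,c,s)$-RLCC, and put $\Delta=2(c-s)-1>0$. Define the constants
$$\Lambda=\frac{A^2(A+1)}\delta,\qquad\theta_2=\frac\delta{5A},\qquad\theta_{r+1}=\frac{\Delta\,\theta_r}{5A(A+1)}\quad(2\le r\le A),\qquad\eta=\frac{\Delta\,\theta_A}{5\Lambda}.$$
Take $\mathcal D$ from Lemma 5.1. It suffices to show that $|\mathcal D|=1$. Below, $z$ is uniform in $\mathcal D$.

Call a position $v$ *$r$-wide* if at least $r$ symbols $\sigma$ satisfy $\Pr[z_v=\sigma]\ge\theta_r$. No position is $(A+1)$-wide.

**Lemma 5.2.** *Let $2\le r\le A$. If no position is $(r+1)$-wide, then no position is $r$-wide.*

*Proof.* Suppose that $v$ is $r$-wide, and let $J$ be a set of $r$ symbols witnessing this. For $j\in J$, write $\mathbb E_j$ for expectation conditioned on $z_v=j$. Apply the notation of Section 2.3 to the corrector for $v$, with
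$$H=\Big\{u:p(u)>\frac{A+1}{\delta n}\Big\},\qquad\text{so that }|H|\le\delta n.$$

For $a\in H$, let $L_a=\{\sigma:\Pr[z_a=\sigma]\ge\theta_{r+1}\}$. By assumption $|L_a|\le r$. Let
$$R(z)=\sum_{a\in H}p(a)\,\mathbf 1[z_a\notin L_a].$$
Since $\Pr[z_a\notin L_a]\le A\theta_{r+1}$, for every $j\in J$ we have
$$\mathbb E_jR\le\frac{(A+1)A\,\theta_{r+1}}{\theta_r}=\frac\Delta5.\tag{3}$$
For $j\in J$, consider the function
$$Q^j(y)=G^j(y)+\sum_{a\in H}\sum_{\sigma\in L_a}T^j_{a,\sigma}(y).$$

**The function $Q^j$ is nearly independent of $z_v$.** Expand $Q^j$ as a sum over trees $\tau$ and their at most $A^2$ leaves. A leaf contributes at most one term. That term is the probability of $\tau$ times the indicator that $y$ matches the leaf's path on its light positions. Apart from constants, each term therefore has the form
$$\Pr[\tau]\cdot\mathbf 1[y_u=\sigma]\,\mathbf 1[y_{u'}=\sigma'],$$
where $u,u'\in V(\tau)$ are light and possibly equal. The terms that mention a given $u$ have total weight at most $A^2p(u)\le\Lambda/n$.

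So the symmetric matrix of this quadratic form in the indicators is nonnegative and has row sums at most $\Lambda/n$. Its norm is then at most $\Lambda/n$. The vector of indicators is $\sqrt n\,\psi_y$, so $Q^j$ is a $\Lambda$-bounded statistic. Lemma 5.1 gives, for all $j,j'\in J$,
$$|\mathbb E_{j'}Q^j-\mathbb EQ^j|\le\frac{\Lambda\eta}{\theta_r}\le\frac\Delta5.\tag{4}$$

**A lower bound from completeness.** Let $z\in\mathcal D$ have $z_v=j$. Since $r\ge2$, some codeword $z'$ has $z'_v\ne j$. Soundness for the word that equals $z$ on $H$ and $z'$ elsewhere gives $B^j(z)\le s$. By (1) and completeness,
$$Q^j(z)\ge G^j(z)+\sum_{a\in H}T^j_{a,z_a}(z)-R(z)\ge c-s-R(z).$$
By (3), $\mathbb E_jQ^j\ge c-s-\Delta/5$. Fix $j_0\in J$. Applying (4) twice gives
$$\mathbb E_{j_0}Q^j\ge c-s-\frac{3\Delta}5\qquad\text{for all }j\in J.\tag{5}$$

**An upper bound from soundness.** Let $z\in\mathcal D$ have $z_v=j_0$. Write $G$ and $T_{a,\sigma}$ for the sums of $G^j(z)$ and $T^j_{a,\sigma}(z)$ over $j\in J\setminus\{j_0\}$. All these outputs are wrong for $z$, so completeness gives
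$$G+\sum_{a\in H}T_{a,z_a}\le1-c.$$
Overwriting each $a\in H$ by a symbol that maximizes $T_{a,\sigma}$ produces a word $\delta$-close to $z$, so soundness gives
$$\sum_{a\in H}\max_\sigma T_{a,\sigma}\le s.$$
The set $L_a\setminus\{z_a\}$ has at most $r-1$ elements if $z_a\in L_a$, and at most $r$ otherwise. Since $T_{a,\sigma}\le p(a)$,
$$\sum_{\sigma\in L_a}T_{a,\sigma}\le T_{a,z_a}+(r-1)\max_\sigma T_{a,\sigma}+p(a)\,\mathbf 1[z_a\notin L_a].$$
Summing over $a$ and adding $G$, we obtain
$$\sum_{j\in J\setminus\{j_0\}}Q^j(z)\le(1-c)+(r-1)s+R(z).$$

Take $\mathbb E_{j_0}$, divide by $r-1\ge1$, and use (3) and (5). This gives
$$c-s-\frac{3\Delta}5\le(1-c)+s+\frac\Delta5.$$
Equivalently, $\Delta\le4\Delta/5$, a contradiction. ∎

By downward induction, no position is 2-wide. At every position, then, some symbol has probability at least $1-A\theta_2$. Two independent uniform elements of $\mathcal D$ therefore have expected distance at most $2A\theta_2=2\delta/5$.

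On the other hand, distinct codewords $z,z'$ have distance greater than $\delta$. Otherwise, at a position $v$ where they differ, the corrector on input $z'$ would output $z'_v$ with probability at least $c>s$, violating soundness for $z$. If $|\mathcal D|\ge2$, the expected distance would thus exceed $\delta/2$. Hence $|\mathcal D|=1$, and
$$\ln|\mathcal C|\le\frac{2\ln(4/\eta)}{\eta^2}\ln(nA)=O(\log n).\qquad∎$$

## 6 Applications

### 6.1 Proof of Corollary 1.8

We use the main coding theorem of [GMWZ]: there are $(3,\delta,1,1/3)$-RLDCs of length $\tilde O(k^2)$, with constant $\delta>0$ and constant alphabet size. If there is no family of 3-query LDCs of polynomial length, take $q=3$. Otherwise, Theorem 1.7(1) gives 2-query RLDCs of polynomial length, and by Theorem 1.2 we may take $q=2$. ∎

### 6.2 Proof of Theorem 1.11

For the upper bound we use the decodable PCP of [GMWZ].

**Theorem 6.1 ([GMWZ, Section 3.3]).** *For every $\varepsilon_0>0$ there is $L$ such that the following holds for every fixed alphabet $\Sigma_0$. Let $\mathcal L\subseteq\Sigma_0^n$ be decided by a circuit of size $N$. There is a bipartite constraint graph with $\tilde O(N)$ vertices and constant alphabet size, together with maps $D_t$ and a distribution over triples $(t,a,b)$, where $t\in[n]$ is uniform and $(a,b)$ is an edge. They satisfy:*

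- **Completeness:** *for each $w\in\mathcal L$, some assignment $\pi$ satisfies the constraint on $(a,b)$ and has $D_t(a,\pi_a)=w_t$, with probability 1.*
- **Soundness:** *for each assignment $\pi$ there is a list $\mathcal W\subseteq\mathcal L$ of size at most $L$ with the following property. The probability that the constraint on $(a,b)$ is satisfied and $D_t(a,\pi_a)\notin\{w'_t:w'\in\mathcal W\}$ is at most $\varepsilon_0$.*

**The verifier.** Sample $(t,a,b)$ and read $\pi_a$. With probability $1/2$, read $\pi_b$ and check the constraint. Otherwise, read $w_t$ and check that $D_t(a,\pi_a)=w_t$. This verifier has perfect completeness.

Fix $\pi$ and its list $\mathcal W$. Let $E$ be the event that $D_t(a,\pi_a)\in\{w'_t:w'\in\mathcal W\}$, and let
$$\mathrm{agr}(w)=\Pr_t\big[w_t\in\{w'_t:w'\in\mathcal W\}\big].$$
The first check passes with probability at most $\Pr[E]+\varepsilon_0$. The second passes with probability at most $1-\Pr[E]+\mathrm{agr}(w)$. Therefore
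$$\Pr[\text{accept}]\le\frac12+\frac{\varepsilon_0+\mathrm{agr}(w)}2.\tag{6}$$
Take $\varepsilon_0=\varepsilon$ and $\eta=1-\varepsilon/L$. If $w$ is $\eta$-far from $\mathcal L$, then $\mathrm{agr}(w)\le\varepsilon$. This proves the first item.

**The lower bound.** Fix a prime $\ell>2/(1-\eta)$, and let $n=\ell^m$ and $d=\lfloor\sqrt n\rfloor$. Let $\mathcal L\subseteq\mathbb F_\ell^n$ consist of the words $(\mathrm{Tr}\,f(\alpha))_{\alpha\in\mathbb F_n}$, where $f\in\mathbb F_n[X]$ has degree less than $d$ and $\mathrm{Tr}$ is the trace to $\mathbb F_\ell$. This is a linear code, so it has polynomial-size circuits. Any $d$ coordinates of a uniformly random codeword are uniform and independent.

A uniformly random word agrees with a fixed codeword in at least $2n/\ell$ positions with probability at most $e^{-n/(3\ell)}$. Since $|\mathcal L|\le n^d$, a random word is $\eta$-far from $\mathcal L$ with probability $1-o(1)$.

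Consider a 2-query PCPP for $\mathcal L$ with soundness error $s<1/2$. Apply Section 2.3 with $H$ the set of proof positions and $j=\text{accept}$. Then $B^j$ depends only on the proof, and $\mathrm{val}^j$ depends only on the input. Since some input is $\eta$-far from $\mathcal L$, soundness gives $B^j\le s$ for every proof. By Fact 2.4,
$$\mathrm{val}^j(w)\ge1-s\ \text{ if }w\in\mathcal L,\qquad\mathrm{val}^j(w)\le s\ \text{ if }w\text{ is }\eta\text{-far from }\mathcal L.$$
Lemma 4.1 now distinguishes a random codeword from a random word, with advantage $1/3-o(1)$, using $O(|\Sigma|^7/(1-2s)^4)$ non-adaptive queries to the input. This requires more than $d$ queries, so $|\Sigma|\ge n^{\Omega(1)}$. ∎

### 6.3 Proof of Theorem 1.9

The construction follows the layout of [GMWZ], with the verifier above in place of their PCPP. Take $L$ from Theorem 6.1 with $\varepsilon_0=\varepsilon/2$. Let $C_0\colon\{0,1\}^k\to\Sigma_0^m$ be a code with $m=O(k)$, constant alphabet size, distance $1-\varepsilon/(2L)$, and encoding and decoding circuits of size $\tilde O(k)$. Such codes are given by [GI], as stated in [GMWZ, Lemma 2.1]. For each $i$, the language
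$$\mathcal L_i=\Big\{\big((C_0(x)_t,x_i)\big)_{t\in[m]}:x\in\{0,1\}^k\Big\}\subseteq(\Sigma_0\times\{0,1\})^m$$
has a circuit of size $\tilde O(k)$.

**The code.** Block $i$ is the honest assignment from Theorem 6.1 for the word of $\mathcal L_i$ that corresponds to $x$. The shared part repeats $C_0(x)$ just enough times to fill at least half of the codeword. The length is $\tilde O(k^2)$.

**The decoder.** Sample $(t,a,b)$, read $\pi_a$ in block $i$, and let $(\sigma,\beta)=D_t(a,\pi_a)$. With probability $1/2$, read $\pi_b$ and check the constraint. Otherwise, check that position $t$ of a random copy of $C_0(x)$ holds $\sigma$. Output $\beta$ if the check passes, and $\bot$ otherwise. Completeness is perfect.

**Soundness.** Let $\delta=\varepsilon/4$, and suppose the received word is $\delta$-close to the encoding of $x$. Let $y$ be the contents of the chosen copy, and let $\kappa$ be its distance from $C_0(x)$. Then $\mathbb E\kappa\le2\delta$.

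If the decoder outputs $1-x_i$, then the verifier of Section 6.2 accepts the input $w=((y_t,1-x_i))_t$ with block $i$ as the proof. A word of $\mathcal L_i$ whose bit is $x_i$ agrees with $w$ nowhere. Every other word of $\mathcal L_i$ comes from a message $x'\ne x$, and $C_0(x')$ agrees with $C_0(x)$ on at most an $\varepsilon/(2L)$ fraction of the positions. Hence $\mathrm{agr}(w)\le\kappa+\varepsilon/2$. By (6), the error is at most
$$\frac12+\frac{\varepsilon/2+2\delta+\varepsilon/2}2\le\frac12+\varepsilon.\qquad∎$$
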